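\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate,1]{label={\upshape(\alph*)},ref=\alph*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Oseledets angles and maximal entropy]{On Oseledets angles and measures of maximal entropy in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the angle between the stable and unstable Oseledets spaces of measures of maximal entropy of $C^\infty$ diffeomorphisms. We prove that every entropy-hyperbolic diffeomorphism, in any dimension, is strongly positively recurrent. Consequently it has finitely many ergodic measures of maximal entropy, as conjectured by Buzzi; these measures mix exponentially up to a period, and the distribution of the angle obeys a power bound. This extends the theorems of Buzzi, Crovisier, and Sarig on surfaces. In dimension $3$ it is enough that the ergodic measures of maximal entropy be hyperbolic with a common index. The results come from an inequality, valid for every $C^\infty$ diffeomorphism, which converts entropy in excess of that of $(k-1)$-dimensional discs into uniform expansion along $k$-planes. We also construct a hyperbolic ergodic measure of maximal entropy whose angle is not log-integrable.
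\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stable and unstable Oseledets spaces}

Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold $M$ of dimension $d\ge2$, and fix $L\ge 2$ such that $\|Df^{\pm1}\|\le L$. All invariant measures are Borel probabilities. At almost every point of an invariant measure $\mu$, the Oseledets theorem provides Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Let $E^u(x)$ and $E^s(x)$ be the sums of the Oseledets spaces with positive and with negative exponents, and let $\theta(x)$ be the least angle between them. An ergodic measure is \emph{hyperbolic} if no exponent vanishes; its \emph{index} is then $\dim E^u$.

Bochi and Lessa \cite{BL} asked whether Oseledets angles are \emph{log-integrable}, which here means $\log\theta\in L^1(\mu)$. For i.i.d.\ products of $2\times2$ matrices they showed that a finite second moment suffices and a finite first moment does not. For general measurable cocycles they showed that the law of the angle is arbitrary. They end with a positive case from smooth dynamics. If $M$ is a surface, $\htop(f)>0$, and $\mu$ is an ergodic \emph{measure of maximal entropy} (MME), then the work of Buzzi, Crovisier, and Sarig gives constants $C,\alpha>0$ such that
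\begin{equation}\label{e.power}
\mu[\theta<t]\le Ct^{\alpha}\quad\text{for all } t>0 .
\end{equation}

The property behind \eqref{e.power} makes sense in every dimension. A set $\Lambda\subseteq M$ is a \emph{$(\chi,\epsilon)$-Pesin block} if there are $K\ge1$ and an invariant splitting $E^s\oplus E^u$ over the orbit of $\Lambda$ such that, for all $x\in\Lambda$, $n\in\Z$, and $l\ge0$,
\begin{equation}\label{e.block}
\max\big(\|Df^{l}|_{E^s(f^nx)}\|,\ \|Df^{-l}|_{E^u(f^nx)}\|\big)\le Ke^{-\chi l+\epsilon|n|}.
\end{equation}
Following \cite{BCS3}, $f$ is \emph{strongly positively recurrent} (SPR) if there is $\chi>0$ with this property: for every $\epsilon>0$ there are a Borel $(\chi,\epsilon)$-Pesin block $\Lambda$ and numbers $h'<\htop(f)$ and $\tau>0$ such that $\mu(\Lambda)>\tau$ for every ergodic $\mu$ with entropy $h(\mu)>h'$.

\begin{theorem}[Buzzi--Crovisier--Sarig \cite{BCS3}]\label{t.BCS}
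An SPR diffeomorphism, in any dimension, has finitely many ergodic MMEs. Each of them, say $\mu$, is hyperbolic and satisfies:
\begin{enumerate}
\item for some $q\ge1$, the ergodic components of $\mu$ under $f^q$ are exponentially mixing for H\"older observables;
\item\label{i.tail} for some $(\chi,\epsilon)$-Pesin block $\Lambda$ with $\epsilon<\chi$, the measure of the set $\{x: f^ix\notin\Lambda \text{ for } 1\le i\le n\}$ decays exponentially in $n$.
\end{enumerate}
\end{theorem}

Part (\ref{i.tail}) implies \eqref{e.power}; see Lemma~\ref{l.angle}. The same authors proved that every $C^\infty$ surface diffeomorphism with positive entropy is SPR \cite{BCS2,BCS3}, after having settled Newhouse's conjecture on the finiteness of MMEs for such maps \cite{BCS1}. We are concerned with what happens when $d>2$.

\subsection{Failure of log-integrability for a measure of maximal entropy}

In higher dimension, hyperbolicity of the measure does not control the angle.

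\begin{theorem}\label{t.example}
There is a $C^\infty$ diffeomorphism of $S^2\times S^1\times S^2$ with a hyperbolic ergodic MME $\mu$ such that $\int|\log\theta|\,d\mu=\infty$.
\end{theorem}

The construction is given in Subsection~\ref{ss.proofs}.

\subsection{A criterion for strong positive recurrence}

On a surface, positive entropy means that curves carry more entropy than points. Buzzi \cite{Buz09} proposed a version of this condition for all dimensions, which we now recall.

We regard $M$ as a submanifold of some $\R^N$ and write $Q^k\coloneqq[0,1]^k$. A \emph{$(k,r)$-cell} is a $C^r$ map $\sigma\colon Q^k\to M$, not necessarily an immersion, such that
\[
\|\sigma\|_r\coloneqq\max_{1\le i\le r}\,\sup\|D^i\sigma\|\le1 .
\]
An \emph{$(n,\delta)$-ball} is a set of the form $\{y:\dist(f^iy,f^ix)<\delta\text{ for }0\le i\le n\}$. Let $N_k(r,n,\delta)$ be the least integer such that the image of every $(k,r)$-cell can be covered by that many $(n,\delta)$-balls. The (uniform) \emph{$k$-dimensional entropy} is
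\[
h_k(f)\coloneqq\inf_{r\ge1}\ \sup_{\delta>0}\ \limsup_{n\to\infty}\frac1n\log N_k(r,n,\delta).
\]
Thus $0=h_0(f)\le\dots\le h_d(f)=\htop(f)$, and $h_k(f)\le k\log\sup\|Df\|$. The diffeomorphism is \emph{entropy-hyperbolic} if, for some $1\le k\le d-1$,
\begin{equation}\label{e.EH}
h_{k-1}(f)<\htop(f)\quad\text{and}\quad h_{d-k-1}(f^{-1})<\htop(f).
\end{equation}
For $d=2$ this just says that $\htop(f)>0$. Buzzi \cite{Buz09} conjectured that entropy-hyperbolic $C^\infty$ diffeomorphisms have finitely many ergodic MMEs. Our main result gives a stronger conclusion from a weaker hypothesis.

\begin{theorem}\label{t.criterion}
Let $f$ be a $C^\infty$ diffeomorphism of a closed $d$-manifold, and let $1\le k\le d-1$. Suppose that $h_{k-1}(f)<\htop(f)$, and that every ergodic MME has at least $d-k$ negative Lyapunov exponents. Then $f$ is SPR.
\end{theorem}

\begin{corollary}\label{c.main}
Let $f$ be a $C^\infty$ diffeomorphism of a closed $d$-manifold with $\htop(f)>0$. Assume one of the following:
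\begin{enumerate}
\item\label{i.EH} $f$ is entropy-hyperbolic;
\item\label{i.one} all ergodic MMEs are hyperbolic of index $1$;
\item\label{i.three} $d=3$ and all ergodic MMEs are hyperbolic with a common index;
\item\label{i.complex} $f$ is an automorphism of a compact complex surface.
\end{enumerate}
Then $f$ is SPR. In particular, it has finitely many ergodic MMEs, and each of them is exponentially mixing up to a period and satisfies \eqref{e.power}.
\end{corollary}

No dominated splitting is assumed. For instance, let $A\in\mathrm{SL}_2(\Z)$ have an eigenvalue $\kappa>1$. Every $C^\infty$ diffeomorphism of the $4$-torus that is homotopic to $A\times A$ and satisfies $\|Df^{\pm1}\|<\kappa^2$ is entropy-hyperbolic, because its entropy is at least $2\log\kappa$ by Yomdin's theorem \cite{Yom87}. Note also that, by (\ref{i.three}), a $C^\infty$ diffeomorphism of a $3$-manifold with positive entropy and a unique MME is SPR if and only if that measure is hyperbolic.

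\subsection{Uniform expansion from entropy}

Theorem~\ref{t.criterion} rests on an inequality that needs no hypothesis on $f$ besides smoothness. Let $G_k$ be the bundle of $k$-planes tangent to $M$. For $K,\chi>0$, put
\[
\Gamma_k(K,\chi)\coloneqq\big\{(x,V)\in G_k:\ \|Df^{-n}|_V\|\le Ke^{-\chi n}\text{ for all }n\ge0\big\},
\]
and let $\Lambda_k(K,\chi)\subseteq M$ be the projection of this set. Both sets are compact.

\begin{theorem}\label{t.expansion}
Let $f$ be a $C^\infty$ diffeomorphism of a closed $d$-manifold, and let $1\le k\le d$. For every $\epsilon>0$ there are $K,\chi>0$ such that every invariant measure $\mu$ satisfies
\[
h(\mu)\le\beta\,\htop(f)+(1-\beta)\,h_{k-1}(f)+\epsilon,
\quad\text{where }\beta\coloneqq\mu\big(\Lambda_k(K,\chi)\big).
\]
\end{theorem}

The point is that $K$ and $\chi$ do not depend on $\mu$. Buzzi \cite{Buz09} had shown that entropy larger than $h_{k-1}(f)$ forces $k$ positive exponents. Uniform estimates for one-dimensional unstable manifolds are due to Buzzi, Crovisier, and Sarig \cite{BCS2}, Burguet \cite{Bur24}, Luo and Yang \cite{LY}, and Burguet, Luo, and Yang \cite{BLY}. From those works we borrow the idea of splitting an orbit according to whether a Yomdin reparametrization has definite size. Ben Ovadia and Burguet \cite{BOB} use reparametrizations of higher-dimensional discs for a different purpose, the construction of measures with absolutely continuous conditionals.

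Our proof uses two further observations. First, a Sard-type lemma shows that, where a reparametrization nearly has rank less than $k$, it can produce only $(k-1)$-dimensional entropy. Second, at a small cost in entropy, all the changes of parameter can be made contracting. Then a reparametrization whose $k$-th singular value is bounded below exhibits a $k$-plane that is uniformly contracted along the whole past.

\subsection{Organization of the paper}

In Section~\ref{s.criterion} we prove Theorem~\ref{t.example}, and deduce Theorem~\ref{t.criterion} and Corollary~\ref{c.main} from Theorem~\ref{t.expansion}. The latter is proved in Section~\ref{s.expansion}, which does not depend on Section~\ref{s.criterion}. Section~\ref{s.conclusion} discusses what is left open.

\section{The example and the criterion}\label{s.criterion}

\subsection{Preparations}

We first record how the angle is controlled.

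\begin{lemma}\label{l.angle}
Every ergodic MME of an SPR diffeomorphism satisfies \eqref{e.power}.
\end{lemma}

\begin{proof}
Take the block $\Lambda$ from Theorem~\ref{t.BCS}(\ref{i.tail}), and choose $l$ such that $e^{(\chi-\epsilon)l}\ge2K$. If $x\in\Lambda$, and $v\in E^u(x)$, $w\in E^s(x)$ are unit vectors, then \eqref{e.block} gives $\|Df^lv\|\ge2$ and $\|Df^lw\|\le1$. Hence $\|v-w\|\ge L^{-l}$, and $\theta$ is bounded below on $\Lambda$. One iterate changes $\sin\theta$ by a factor of at most $L^2$. So, for some $c>0$, the inequality $\theta(x)<cL^{-2n}$ implies that $f^ix\notin\Lambda$ for $1\le i\le n$. This event has exponentially small measure.
\end{proof}

We will use Newhouse's theorem \cite{New}: since $f$ is $C^\infty$, the map $\mu\mapsto h(\mu)$ is upper semicontinuous. In particular, the MMEs form a nonempty compact set. Almost every ergodic component of an MME is an MME.

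Consider the following property:
\begin{itemize}
\item[$(\mathrm E_k)$] For every $\epsilon>0$ there are $K,\chi>0$ and $h'<\htop(f)$ such that $\mu(\Lambda_k(K,\chi))>1-\epsilon$ for every invariant $\mu$ with $h(\mu)>h'$.
\end{itemize}
By Theorem~\ref{t.expansion}, it holds whenever $h_{k-1}(f)<\htop(f)$. If $(x,V)\in\Gamma_k(K,\chi)$ and $x$ is Oseledets regular, then $V\subseteq E^u(x)$. Therefore $(\mathrm E_k)$ implies that every MME has at least $k$ positive exponents almost everywhere.

Let $\hat f$ be the map induced by $Df$ on $G_k$. Define continuous functions on $G_k$ by
\[
a_l(x,V)\coloneqq\log\big\|(Df^l|_V)^{-1}\big\|,\qquad
b_l(x,V)\coloneqq\log\big\|Df^l|_{T_xM/V}\big\|,
\]
where the last norm is that of the induced map between quotient spaces. Both sequences are subadditive over $\hat f$, and $|a_l|,|b_l|\le l\log L$. If $\dim E^u=k$ almost everywhere for $\mu$, let $\hat\mu$ be the image of $\mu$ under $x\mapsto(x,E^u(x))$. This measure is $\hat f$-invariant, and $\hat\mu$-almost everywhere
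\begin{equation}\label{e.limits}
a_l/l\to-\lambda_k,\qquad b_l/l\to\lambda_{k+1}.
\end{equation}

\begin{lemma}[Continuity of the unstable bundle]\label{l.continuity}
Assume that $(\mathrm E_k)$ holds and that every ergodic MME has at least $d-k$ negative exponents. Let $\mu_n\to\mu$ be invariant measures, each of which is ergodic or an MME, such that $h(\mu_n)\to\htop(f)$. Then $\mu$ is an MME, $\dim E^u=k$ almost everywhere for $\mu_n$ when $n$ is large, and $\hat\mu_n\to\hat\mu$.
\end{lemma}

\begin{proof}
The limit $\mu$ is an MME by upper semicontinuity. By the hypotheses, every MME satisfies $\lambda_k>0>\lambda_{k+1}$ almost everywhere. In particular $\hat\mu$ is defined.

Given $\epsilon>0$, let $\Gamma\coloneqq\Gamma_k(K,\chi)$ and $\Lambda\coloneqq\Lambda_k(K,\chi)$ be provided by $(\mathrm E_k)$. Fix a Borel section $x\mapsto V(x)$ of $G_k$ such that $(x,V(x))\in\Gamma$ for $x\in\Lambda$. Let $\nu_n$ be the image of $\mu_n$ under this section, and let $\nu$ be any accumulation point of $(\nu_n)$. Then $\nu$ projects to $\mu$, and $\nu(\Gamma)\ge1-\epsilon$ because $\Gamma$ is compact. Over $\mu$-almost every $x$, the only possible point of $\Gamma$ is $(x,E^u(x))$. Hence
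\begin{equation}\label{e.close}
\nu|_\Gamma\le\hat\mu,\qquad \nu(\Gamma)\ge1-\epsilon .
\end{equation}

For large $n$, an ergodic $\mu_n$ charges $\Lambda$, and so it has at least $k$ positive exponents. Suppose, for a contradiction, that along a subsequence $\mu_n$ is ergodic with exactly $p>k$ positive exponents. By \eqref{e.limits}, there is $c>0$ such that $\int b_l\,d\hat\mu\le-cl$ for all large $l$. We take $\epsilon$ so small that $4d\epsilon\log L<c$. For $\mu_n$-almost every $x$, the set
\[
\mathcal E_x\coloneqq\{v\in E^u(x):\|Df^{-j}v\|\le1\text{ for all }j\ge0\}
\]
is a symmetric convex body in $E^u(x)$. Put $\phi(x)\coloneqq\log\vol_p\mathcal E_x$. Since $\mathcal E_{f^lx}\subseteq Df^l\mathcal E_x$, we have
\begin{equation}\label{e.crude}
\phi(f^lx)-\phi(x)\le dl\log L .
\end{equation}

Now let $x\in\Lambda$ and $V\coloneqq V(x)$. Then $\mathcal E_x$ contains the ball of radius $1/K$ in $V$. Denote by $\mathcal E_x/V$ the image of $\mathcal E_x$ in $E^u(x)/V$. By convexity, the fiber of $\mathcal E_x$ over each point of $\frac12(\mathcal E_x/V)$ contains a $k$-ball of radius $1/(2K)$. On the other hand, $\mathcal E_{f^lx}$ lies in the unit ball. Thus, with constants depending only on $K$ and $d$,
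\[
\vol_p\mathcal E_{f^lx}\le C\vol_{p-k}(\mathcal E_{f^lx}/Df^lV)
\le Ce^{(p-k)b_l(x,V)}\vol_{p-k}(\mathcal E_x/V)
\le C'e^{(p-k)b_l(x,V)}\vol_p\mathcal E_x .
\]
We use this on $\Lambda$ and \eqref{e.crude} outside $\Lambda$, and obtain
\[
\int(\phi\circ f^l-\phi)\,d\mu_n\le(p-k)\int b_l\,d\nu_n+2d\epsilon l\log L+C'' .
\]
By \eqref{e.close}, $\limsup_n\int b_l\,d\nu_n\le(-c+2\epsilon\log L)\,l$. So the upper limit of the right-hand side is at most $(-c+4d\epsilon\log L)\,l+C''$, which is negative if $l$ is large. Fix such an $l$. For large $n$ in the subsequence, the function $\phi\circ f^l-\phi$ is bounded above and has negative integral. By the ergodic theorem, $\phi(f^{jl}x)\to-\infty$ on a set of positive $\mu_n$-measure, contradicting Poincar\'e recurrence.

Hence $\dim E^u=k$ for $\mu_n$ when $n$ is large. Then $V(x)=E^u(x)$ for $\mu_n$-almost every $x\in\Lambda$, so $\hat\mu_n(\Gamma)>1-\epsilon$. Every accumulation point of $(\hat\mu_n)$ therefore satisfies \eqref{e.close}. Since $\epsilon$ is arbitrary, it equals $\hat\mu$.
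\end{proof}

\subsection{Proofs of the theorems}\label{ss.proofs}

\begin{proof}[Proof of Theorem~\ref{t.example}]
We drive a triangular cocycle, of the kind used in \cite{BL}, by a Markov chain with long excursions, of the kind studied by Lamperti \cite{Lam}.

Identify $S^1$ with $\R\cup\{\infty\}$. For $s\in[-1,1]$, the formula
\[
g_s(u)\coloneqq u+s-\psi(u),\qquad\text{where }\psi(u)\coloneqq\frac34\cdot\frac{u}{1+u^2},
\]
defines a smooth family of circle diffeomorphisms. Consider the Markov chain $u_{n+1}=g_{\omega_n}(u_n)$ on $\R$, where the $\omega_n$ are independent fair signs. If it starts at $u$, then as $|u|\to\infty$,
\[
\mathbb E(u_1^2)-u^2\to-\tfrac12,\qquad \mathbb E(|u_1|^3)-|u|^3=\tfrac34|u|+o(1).
\]
By the first relation, the expected proportion of time that the chain spends in a large interval stays bounded away from zero. Averaging its laws on the circle, discarding any mass at $\infty$, and taking an ergodic component, we get an ergodic stationary probability $\nu$ on $\R$.

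Since $g_1(u)\ge u+\frac58$, the measure $\nu$ has unbounded support and is not $g_1$-invariant. A stationary measure on the circle with nonnegative Lyapunov exponent is invariant under almost every map \cite{Cra}. So the exponent of $\nu$ is negative.

Fix $R\ge2$ such that $\nu((-R,R))>0$ and $\mathbb E(|u_1|^3)\ge|u|^3$ whenever $|u|>R$. Let $T$ be the first time at which $|u_n|\le R$. We claim that $\mathbb E(T^2)=\infty$ whenever $|u_0|>R$. By symmetry, assume $u_0>R$. For $n\le T$ we have $0<u_n\le u_0+\omega_0+\dots+\omega_{n-1}$. If $\mathbb E(T^2)$ were finite, the Burkholder--Davis--Gundy inequality would give $\sup_{n\le T}u_n\in L^4$. Optional stopping for the submartingale $u_{\min(n,T)}^3$ would then yield $u_0^3\le R^3$, which is false.

In the stationary chain $(u_n)_{n\in\Z}$, let $\ell\ge0$ be the largest integer such that $|u_{-1}|,\dots,|u_{-\ell}|>R$. The event $|u_{-1}|\le R<|u_0|$ has positive probability. Summing over excursions and using the Markov property,
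\begin{equation}\label{e.ell}
\mathbb E(\ell)=\mathbb E\big(\tfrac12T(T+1)\,\mathbf 1_{|u_{-1}|\le R<|u_0|}\big)=\infty .
\end{equation}

Let $A$ be Smale's horseshoe diffeomorphism of $S^2$, which has entropy $\log2$. Code its horseshoe by $\{-1,1\}^{\Z}$, and choose a smooth function $s\colon S^2\to[-1,1]$ equal to the zeroth symbol near the horseshoe. Choose a smooth function $\xi$ on $S^1$ such that $\xi(u)=1$ for $|u|\ge R$ and $\int\xi\,d\nu<-1$. Define
\[
f(x,u,z)\coloneqq\Big(Ax,\ g_{s(x)}(u),\ \frac{B(u)z}{\|B(u)z\|}\Big),\qquad
B(u)\coloneqq\begin{pmatrix}e^{\xi(u)}&1&0\\0&1&0\\0&0&e^{-1}\end{pmatrix}.
\]
Under $n$ successive fiber maps, the preimages of a finite set cut $S^1$ into $O(n)$ arcs, and the preimages of finitely many great circles cut $S^2$ into $O(n^2)$ pieces. So both extensions have zero entropy on the fibers, and Bowen's inequality \cite{Bow} gives $\htop(f)=\log2$.

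The stationary chain defines an ergodic measure $\mu$ on $\{z=(0,0,1)\}$. It projects to the fair Bernoulli measure, so it is an MME. Along $\{z=(0,0,1)\}$, the derivative is the direct sum of the derivative of the first two coordinates, whose exponents are nonzero, and of the cocycle
\[
e\begin{pmatrix}e^{\xi(u)}&1\\0&1\end{pmatrix}.
\]
The exponents of the latter are $1$ and $1+\int\xi\,d\nu<0$, so $\mu$ is hyperbolic. Its stable direction is spanned by $(1,0)$ and its unstable direction by $(X,1)$, where (see \cite[Lemma~5]{BL})
\[
X=\sum_{n\ge0}e^{\xi(u_{-1})+\dots+\xi(u_{-n})}\ge e^{\ell}.
\]
Hence $\theta\le e^{-\ell}$, and \eqref{e.ell} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
We will use the inequality $h_{k-1}(f)<\htop(f)$ only through $(\mathrm E_k)$. By Lemma~\ref{l.continuity}, the set $\mathcal M\coloneqq\{\hat\mu:\mu\text{ is an MME}\}$ is compact. The functions
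\[
\hat\mu\mapsto\inf_l\frac1l\int a_l\,d\hat\mu=-\int\lambda_k\,d\mu,\qquad
\hat\mu\mapsto\inf_l\frac1l\int b_l\,d\hat\mu=\int\lambda_{k+1}\,d\mu
\]
are negative and upper semicontinuous on $\mathcal M$. So both are at most $-2\chi$, for some $\chi>0$. Applying this to ergodic components, we get $\lambda_k\ge2\chi$ and $\lambda_{k+1}\le-2\chi$ almost everywhere for every MME.

The functions
\[
c_l\coloneqq\max(0,\ a_l+2\chi l,\ b_l+2\chi l)
\]
are continuous and subadditive. By \eqref{e.limits}, $\frac1l\int c_l\,d\hat\mu\to0$ for each $\hat\mu\in\mathcal M$. Along $l=2^j$ the convergence is monotone, hence uniform by Dini's theorem.

Let $\epsilon>0$, and put $\gamma\coloneqq\min(\epsilon,\chi)/12$. Choose $m$ such that $\int c_m\,d\hat\mu<\gamma m$ on $\mathcal M$. By Lemma~\ref{l.continuity}, there is $h'<\htop(f)$ such that every ergodic $\mu$ with $h(\mu)>h'$ has $\dim E^u=k$ and satisfies the same inequality. Fix such a $\mu$. Below, $C$ denotes constants independent of $\mu$.

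By the maximal ergodic inequality, on a set of $\hat\mu$-measure greater than $1/2$, all the forward averages of $c_m/m$ (starting at time $0$) and all the backward averages (starting at time $-1$) are at most $4\gamma$. Let $\hat x=(x,E^u(x))$ belong to this set. Subadditivity gives $c_l\le C+\frac1m\sum_{i=0}^{l-1}c_m\circ\hat f^i$. Therefore, for all $n\in\Z$ and $l\ge0$,
\begin{equation}\label{e.tempered}
\max(a_l,b_l)(\hat f^n\hat x)\le C+4\gamma|n|-(2\chi-4\gamma)\,l .
\end{equation}
In particular, $\|Df^{-l}|_{E^u(f^nx)}\|\le Ce^{4\gamma|n|-(2\chi-8\gamma)l}$.

With respect to the splittings $E^u\oplus(E^u)^\perp$, write
\[
Df(f^nx)=\begin{pmatrix}U_n&W_n\\0&S_n\end{pmatrix},
\]
and define maps $\Xi_n\colon E^u(f^nx)^\perp\to E^u(f^nx)$ by
\[
\Xi_n\coloneqq-\sum_{j\ge0}(U_{n+j}\cdots U_n)^{-1}\,W_{n+j}\,S_{n+j-1}\cdots S_n .
\]
By \eqref{e.tempered}, the series converges and $\|\Xi_n\|\le Ce^{8\gamma|n|}$. Since $U_n\Xi_n+W_n=\Xi_{n+1}S_n$, the graphs of the $\Xi_n$ form an invariant complement $E^s$ to $E^u$. Moreover,
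\[
\|Df^l|_{E^s(f^nx)}\|\le(1+\|\Xi_{n+l}\|)\,\|S_{n+l-1}\cdots S_n\|\le Ce^{12\gamma|n|-(2\chi-12\gamma)l}.
\]
So $x$ satisfies \eqref{e.block} with a constant $K$ independent of $\mu$. The set of all points that satisfy \eqref{e.block} with this $K$ and with $\dim E^u=k$ is a closed $(\chi,\epsilon)$-Pesin block. It has measure greater than $1/2$ for every ergodic $\mu$ with $h(\mu)>h'$. Hence $f$ is SPR.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
In case (\ref{i.EH}), the inverse $f^{-1}$ satisfies $(\mathrm E_{d-k})$. So every MME of $f$ has at least $d-k$ negative exponents, and Theorem~\ref{t.criterion} applies. Case (\ref{i.one}) is that theorem with $k=1$, since $h_0(f)=0$.

Positive entropy gives $(\mathrm E_1)$ for both $f$ and $f^{-1}$. Thus the common index in case (\ref{i.three}) is $1$ or $2$, and we apply (\ref{i.one}) to $f$ or to $f^{-1}$; the SPR property is invariant under inversion.

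In case (\ref{i.complex}), use a Hermitian metric. A real line and its complex span are then contracted by the same factors. So $(\mathrm E_1)$ implies $(\mathrm E_2)$, for both $f$ and $f^{-1}$, and the proof of Theorem~\ref{t.criterion} applies with $k=2$ and $d=4$.

The remaining assertions follow from Theorem~\ref{t.BCS} and Lemma~\ref{l.angle}.
\end{proof}

\section{Uniform expansion from entropy}\label{s.expansion}

This section is devoted to Theorem~\ref{t.expansion}. The integer $k$ is fixed throughout.

\subsection{Reparametrizations}

The \emph{complexity} of a semialgebraic set bounds the number and the degrees of the polynomials that define it. We use the following standard facts \cite{BCR}. Sets defined by a fixed first-order formula from sets of bounded complexity have bounded complexity. A semialgebraic map of bounded complexity has a section of bounded complexity over its image. Closure preserves dimension, and the relative boundary of a semialgebraic subset of a $j$-dimensional semialgebraic manifold has dimension less than $j$.

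We also need two results of Yomdin and Gromov \cite{Yom87,Gro}; see also \cite{Buz97,Bur08}.

\begin{lemma}[Algebraic lemma]\label{l.algebraic}
A compact semialgebraic subset of $\R^N$ of dimension at most $j$ is the union of the images of at most $C$ maps $\zeta\colon Q^j\to\R^N$ with $\|\zeta\|_r\le1$. The constant $C$ depends only on $r$, $N$, and bounds for the diameter and the complexity of the set.
\end{lemma}

\begin{lemma}[Reparametrization of dynamical balls]\label{l.Yomdin}
For every $\epsilon>0$ and every sufficiently large $r$, there are $\delta,C>0$ with the following property. Given $n\ge1$, a $(d,r)$-cell $\sigma$, and an $(n,\delta)$-ball $B$, the set $\sigma^{-1}(B)$ is covered by the images of at most $Ce^{\epsilon n}$ maps $\zeta\colon Q^d\to Q^d$ of class $C^r$ such that $\|D\zeta\|\le1$ and $f^n\circ\sigma\circ\zeta$ is a $(d,r)$-cell.
\end{lemma}

\subsection{Near-critical values}

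Given a $(d,r)$-cell $\sigma$ and $\eta>0$, let
\[
\mathrm{Thin}(\sigma,\eta)\coloneqq\big\{t\in Q^d:\ \|{\textstyle\bigwedge^k}D\sigma(t)\|\le\eta\big\}.
\]
The next lemma is a variant of Yomdin's quantitative Sard theorem \cite{Yom83}. We cover the near-critical values by neighborhoods of cells instead of by balls.

\begin{lemma}\label{l.Sard}
For each $r\ge2$ there is $C$ such that the following holds for all sufficiently small $\eta>0$. For every $(d,r)$-cell $\sigma$, the set $\sigma(\mathrm{Thin}(\sigma,\eta))$ lies within distance $C\eta^{1/d}$ of the union of the images of at most $C\eta^{-d/(r-1)}$ $(k-1,r)$-cells.
\end{lemma}

\begin{proof}
All constants and complexity bounds below depend only on $r$ and $M$. Divide $Q^d$ into at most $C\eta^{-d/(r-1)}$ cubes of side at most $\eta^{1/(r-1)}$. Fix one of them, $Q$, and let $P\colon Q\to\R^N$ be the Taylor polynomial of $\sigma$ of degree $r-1$ at its center. On $Q$ we have $\|P-\sigma\|\le C\eta$ and $\|DP-D\sigma\|\le C\eta$. Hence $Q\cap\mathrm{Thin}(\sigma,\eta)$ is contained in
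\[
Z\coloneqq\big\{t\in Q:\ \|{\textstyle\bigwedge^k}DP(t)\|\le C\eta\big\},
\]
a compact semialgebraic set of bounded complexity.

We claim that, for $k\le j\le d$ and every coordinate projection $\pi\colon\R^N\to\R^j$,
\begin{equation}\label{e.shadow}
\vol_j\pi(P(Z))\le C\eta .
\end{equation}
Indeed, there is a semialgebraic subset of $Z$, of bounded complexity, which $\pi\circ P$ maps bijectively onto $\pi(P(Z))$. Its closure has dimension at most $j$. By Lemma~\ref{l.algebraic}, this closure is covered by boundedly many maps $\zeta\colon Q^j\to Z$ with $\|D\zeta\|\le1$. Since $DP$ is bounded and $j\ge k$, the Jacobian of $\pi\circ P\circ\zeta$ is at most $C\eta$. This proves \eqref{e.shadow}.

Now let $S\subseteq P(Z)$ be a compact semialgebraic set of bounded complexity and of dimension at most $j$, where $k\le j\le d$. We will find a compact semialgebraic subset $S'\subseteq S$, of bounded complexity and of dimension less than $j$, such that $S$ lies within distance $C\eta^{1/d}$ of $S'$.

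Let $S_0$ be the set of points near which $S$ is a $C^1$ submanifold of dimension $j$. It is open in $S$, and $S\setminus S_0$ has dimension less than $j$. For each coordinate projection $\pi\colon\R^N\to\R^j$, put
\[
S_\pi\coloneqq\{y\in S_0:\ \|\pi v\|\ge c\|v\|\text{ for all }v\in T_yS_0\}.
\]
If $c>0$ is small enough in terms of $N$, these sets cover $S_0$. Let $S'$ be the union of $S\setminus S_0$ and of the boundaries, relative to $S_0$, of the sets $S_\pi$. It is compact, has bounded complexity, and has dimension less than $j$.

Let $y\in S\setminus S'$, and let $Y$ be its connected component in $S\setminus S'$. Then $Y\subseteq S_\pi$ for some $\pi$, so $\pi|_Y$ is a local diffeomorphism. A unit speed ray from $\pi(y)$ lifts to a path in $Y$ that starts at $y$ and has speed at most $1/c$. The lift can be continued until it converges to a point of $S'$. Thus, whenever $\rho<c\dist(y,S')$, the set $\pi(Y)$ contains the ball of radius $\rho$ about $\pi(y)$. By \eqref{e.shadow}, $\rho^j\le C\eta$. Hence $\dist(y,S')\le C\eta^{1/d}$, as required.

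Start with $S=P(Z)$ and apply this step for $j=d,d-1,\dots,k$. We obtain a compact semialgebraic set $S^*\subseteq P(Z)$, of bounded complexity and of dimension at most $k-1$, such that $P(Z)$ lies within $C\eta^{1/d}$ of $S^*$. Parametrize $S^*$ by Lemma~\ref{l.algebraic}. Since $S^*$ lies within $C\eta$ of $M$, we can compose the parametrizations with a fixed smooth retraction of a neighborhood of $M$ onto $M$. After a bounded subdivision of $Q^{k-1}$, they become $(k-1,r)$-cells. Doing this for every cube $Q$ proves the lemma.
\end{proof}

\subsection{Contracting subdivisions}

Write $H_0\coloneqq h_{k-1}(f)$ and $H_1\coloneqq\htop(f)$.

\begin{lemma}\label{l.step}
Let $\epsilon>0$ and $\chi\coloneqq\epsilon/d$. There are integers $r,m$, with $e^{\epsilon m}\ge2$, and a number $\eta\in(0,1)$ such that the following holds. Every $(d,r)$-cell $\sigma$ has two families $\mathcal F_0(\sigma)$ and $\mathcal F_1(\sigma)$ of $C^r$ maps $Q^d\to Q^d$ such that:
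\begin{enumerate}
\item the images of the maps in $\mathcal F_0(\sigma)$ cover $\mathrm{Thin}(\sigma,\eta)$, and the images of the maps in $\mathcal F_1(\sigma)$ cover $Q^d$;
\item for each $\zeta$ in either family, $\|D\zeta\|\le e^{-\chi m}$ and $f^m\circ\sigma\circ\zeta$ is a $(d,r)$-cell;
\item $\#\mathcal F_s(\sigma)\le e^{(H_s+5\epsilon)m}$ for $s=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r$ so large that Lemma~\ref{l.Yomdin} applies, that $L^{d^2/(r-1)}\le e^\epsilon$, and that
\[
\sup_{\delta>0}\,\limsup_{n\to\infty}\frac1n\log N_{k-1}(r,n,\delta)<H_0+\epsilon .
\]
Let $\delta$ be given by Lemma~\ref{l.Yomdin}. In what follows, $m$ is large and the constants are independent of $m$ and $\sigma$.

Put $\eta\coloneqq cL^{-dm}$, where $c>0$ is so small that the distance in Lemma~\ref{l.Sard} is less than $\frac12\delta L^{-m}$. That lemma provides at most $Ce^{\epsilon m}$ cells of dimension $k-1$. The image of each is covered by at most $e^{(H_0+\epsilon)m}$ $(m,\delta/2)$-balls. Hence $\sigma(\mathrm{Thin}(\sigma,\eta))$ is covered by at most $Ce^{(H_0+2\epsilon)m}$ $(m,\delta)$-balls. The whole of $M$ is covered by at most $e^{(H_1+\epsilon)m}$ such balls.

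Apply Lemma~\ref{l.Yomdin} to each ball of these two covers. Then divide $Q^d$ into $\lceil e^{\chi m}\rceil^d\le2^de^{\epsilon m}$ equal cubes, and precompose each reparametrization with the homotheties from $Q^d$ onto these cubes. This gives families that satisfy (a) and (b) and have at most $Ce^{(H_s+4\epsilon)m}$ elements. So (c) holds for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.expansion}]
Let $\chi,r,m,\eta$ be as in Lemma~\ref{l.step}, and put $K\coloneqq\eta^{-1}(Le^\chi)^{2m}$. We prove the inequality with $6\epsilon$ in place of $\epsilon$. Both of its sides can be integrated over the ergodic decomposition, so we may assume that $\mu$ is ergodic.

Fix a finite family of $(d,r)$-cells whose images cover $M$. For each $x\in M$, choose a cell $\sigma_0$ in this family and $t_0\in Q^d$ such that $\sigma_0(t_0)=x$. Given $\sigma_i$ and $t_i$, put $s_i\coloneqq0$ if $t_i\in\mathrm{Thin}(\sigma_i,\eta)$, and $s_i\coloneqq1$ otherwise. Choose $\zeta_i\in\mathcal F_{s_i}(\sigma_i)$ and $t_{i+1}\in Q^d$ such that $\zeta_i(t_{i+1})=t_i$, and set $\sigma_{i+1}\coloneqq f^m\circ\sigma_i\circ\zeta_i$. These choices need not be measurable in $x$. We have $\sigma_i(t_i)=f^{im}x$ and, for $0\le j\le i$,
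\[
f^{-jm}\circ\sigma_i=\sigma_{i-j}\circ\zeta_{i-j}\circ\dots\circ\zeta_{i-1}.
\]
Consequently,
\begin{equation}\label{e.past}
\|D(f^{-jm}\circ\sigma_i)\|\le e^{-\chi jm}.
\end{equation}

For $q\ge1$, let $\Lambda^q$ be the set of points at which some $k$-plane $V$ satisfies $\|Df^{-n}|_V\|\le Ke^{-\chi n}$ for $0\le n\le q$. These sets are compact, and they decrease to $\Lambda_k(K,\chi)$ as $q\to\infty$.

Suppose that $s_i=1$. All singular values of $D\sigma_i(t_i)$ are at most $1$, so the $k$-th one exceeds $\eta$. Thus there is a $k$-plane $V$ at $f^{im}x$ whose unit vectors have the form $D\sigma_i(t_i)w$ with $\|w\|\le\eta^{-1}$. By \eqref{e.past},
\[
\|Df^{-jm}|_V\|\le\eta^{-1}e^{-\chi jm}\quad\text{for }0\le j\le i .
\]
By the choice of $K$, which absorbs up to $2m$ additional iterates,
\begin{equation}\label{e.thick}
s_i=1\text{ and }im\ge q\quad\Longrightarrow\quad f^{im+l}x\in\Lambda^q\text{ for }0\le l<m .
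\end{equation}

Take any $\beta'>\mu(\Lambda_k(K,\ch))$, and choose $q$ such that $\mu(\Lambda^q)<\beta'$. Let $Y_n$ be the set of points that visit $\Lambda^q$ at most $\beta'nm-q-m$ times during their first $nm$ iterates. By the ergodic theorem, $\mu(Y_n)\to1$. If $x\in Y_n$, then by \eqref{e.thick} at most $\beta'n$ of the symbols $s_0,\dots,s_{n-1}$ equal $1$. Since $H_0\le H_1$, the number of sequences $(\sigma_0,\zeta_0,\dots,\zeta_{n-1})$ arising from points of $Y_n$ is at most
\begin{equation}\label{e.count}
C\,2^n\exp\big[nm\big(\beta'H_1+(1-\beta')H_0+5\epsilon\big)\big].
\end{equation}

All the points with a given sequence lie in $f^{-nm}(\sigma_n(Q^d))$. By \eqref{e.past}, the image of this set under $f^{im}$ has diameter at most $\sqrt d\,e^{-\chi m(n-i)}$, for $0\le i\le n$. So, for every $\delta'>0$, the set is contained in a single $((n-J)m,\delta')$-ball, where $J$ does not depend on $n$.

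By Katok's entropy formula \cite{Kat}, $h(\mu)$ is the limit, as $\delta'\to0$, of the lower exponential growth rate of the number of $(n,\delta')$-balls needed to cover a set of measure $1/2$. Since $2\le e^{\epsilon m}$, the bound \eqref{e.count} gives
\[
h(\mu)\le\beta'H_1+(1-\beta')H_0+6\epsilon .
\]
Letting $\beta'$ decrease to $\mu(\Lambda_k(K,\chi))$ completes the proof.
\end{proof}

\section{Conclusions and comments}\label{s.conclusion}

The power bound for the Oseledets angle of an MME, known on surfaces, holds in every dimension provided that discs of lower dimension carry less entropy. By Theorem~\ref{t.example}, hyperbolicity of one MME is not enough even for log-integrability.

Lemma~\ref{l.continuity} has another consequence. The sum of the positive exponents of $\mu$ is the integral of the continuous function $\log|\det Df|_V|$ with respect to $\hat\mu$. So, under the hypotheses of Theorem~\ref{t.criterion}, this sum is continuous along convergent sequences of ergodic measures whose entropies tend to $\htop(f)$. For surfaces, this was proved in \cite{BCS2}.

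Several questions are not settled here. Our bound concerns the angle between $E^s$ and $E^u$; it says nothing about the angles between Oseledets spaces whose exponents have the same sign. We have not determined whether Corollary~\ref{c.main}(\ref{i.three}) remains true when $d\ge4$, or when MMEs of different indices coexist. Finally, for $C^r$ maps, both Lemma~\ref{l.Yomdin} and Lemma~\ref{l.Sard} cost an amount of entropy of order $(\log L)/r$. This loss prevents our argument from giving $(\mathrm E_k)$, and it would be interesting to know which entropy gap implies the SPR property in finite smoothness.

\end{document}
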